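\documentclass[a4paper,11pt]{article}
\usepackage[british]{babel}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\parskip\medskipamount

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\IP}{\mathrm{IP}}
\newcommand{\RW}{\mathrm{RW}}
\newcommand{\EX}{\mathrm{EX}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tv}{_{\mathrm{TV}}}
\newcommand{\hs}{_{\mathrm{HS}}}
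\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}

\begin{document}

\title{The interchange process with any number of particles mixes as fast as independent random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the $k$-particle interchange process $\IP(k)$ on an arbitrary weighted hypergraph with $n$ vertices, where the contents of a ringing hyperedge are permuted uniformly. Writing $\RW(k)$ for $k$ independent copies of $\IP(1)$, we prove that
\[
\tmix^{\IP(k)}(\eps)\le C\,\tmix^{\RW(1)}(\eps/k)\le 6C\,\tmix^{\RW(k)}(\eps)
\qquad\text{for all }k\le n,\ \eps\le 1/4,
\]
with $C$ universal. For these processes this removes the hypothesis of rare interactions from a theorem of Hermon and Pymar, and replaces their two-particle mixing time by that of one walk. For graphs it proves Oliveira's conjecture.

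We also prove that the spectral gaps of $\IP(n)$ and $\RW(1)$ differ by a factor of at most $800$, which is Caputo's conjecture up to a constant. This follows from a comparison of Dirichlet forms conjectured by Hermon and Salez. For arbitrary, non-uniform permutation laws, we show that the hypothesis of Hermon and Pymar cannot be weakened by more than logarithmic factors.
\end{abstract}

\section{Introduction}

Let $(V,E)$ be a connected hypergraph with $n\ge2$ vertices, whose hyperedges have size at least two and carry rates $r_e>0$. Place $k$ labelled particles on distinct vertices. Each hyperedge $e$ rings at rate $r_e$, and at each ring a random permutation of $e$ is applied to its contents. This is the \emph{interchange process} $\IP(k)$. Forgetting the labels gives the \emph{exclusion process} $\EX(k)$, and $\RW(k)$ denotes $k$ independent copies of the random walk $\RW(1)=\IP(1)$. The process is called \emph{uniform} if each permutation is uniformly distributed on the symmetric group of its hyperedge. The usual interchange process on a weighted graph is uniform, since swapping at rate $r$ is the same as applying a uniform permutation at rate $2r$.

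Two conjectures predict that one particle governs the whole system. Oliveira \cite{Ol} conjectured that on graphs the interacting particles mix, up to a universal constant, at least as fast as independent ones. Caputo (see \cite{Ce}) conjectured that in every uniform interchange process $\IP(n)$ and $\RW(1)$ have the same spectral gap. For graphs the latter is the theorem of Caputo, Liggett and Richthammer \cite{CLR}. For hypergraphs it is known in special cases \cite{BC,AKP}.

Mixing bounds have come from two main sources. One is the chameleon process, which Morris \cite{Mo} introduced for tori and which was developed for graphs in \cite{Ol,HP20} and for regular hypergraphs in \cite{CP}. The other is the octopus inequality of \cite{CLR}, exploited in \cite{AK,HS,HKS,Al}.

Hermon and Pymar \cite{HP} gave a direct argument which works for arbitrary permutation laws, provided the particles seldom interact. Write $\tmix^{X}(\eps)$ for the $\eps$ total-variation mixing time of a process $X$, and put
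\begin{equation}\label{e:delta}
R=\sum_e r_e|e|(|e|-1),\qquad \delta(\eps,k)=8Rkn^{-2}\,\tmix^{\IP(2)}\Big(\frac{\eps}{8k}\Big).
\end{equation}
Their main result \cite[Theorem 1.4]{HP} assumes $\delta<1$. It gives $\tmix^{\IP(k)}(\eps)\le C(1+1/b)\,\tmix^{\IP(2)}(\eps)$ for $\eps\le\frac14\wedge\frac1k$ when $\delta\le(\eps/k)^b$. The assumption is a real restriction: on a long cycle it fails for every $k$.

\subsection{Results}

We write $\trel^X$ for the inverse spectral gap of $X$, and omit $\eps$ from $\tmix^X(\eps)$ when it equals $1/4$. The letters $C$ and $c$ denote positive universal constants, which may change from line to line. We begin with the case of a full system.

\begin{thm}[Bound for $n$ particles]\label{T:full}
Every uniform interchange process satisfies, for all $0<\eps\le1/4$,
\[
\tmix^{\IP(n)}(\eps)\le C\,\trel^{\RW(1)}\log(n/\eps).
\]
\end{thm}

When $k$ is small, $\trel^{\RW(1)}\log n$ can be much larger than the mixing time of $k$ independent walks. Our main result covers all $k$.

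\begin{thm}[Bound for hypergraphs]\label{T:main}
Every uniform interchange process satisfies, for all $1\le k\le n$ and $0<\eps\le1/4$,
\[
\tmix^{\IP(k)}(\eps)\le C\,\tmix^{\RW(1)}(\eps/k)\le 6C\,\tmix^{\RW(k)}(\eps).
\]
\end{thm}

\begin{rmk}
\begin{enumerate}
\item In the range $\eps\le\frac14\wedge\frac1k$ treated in \cite{HP}, the bound is optimal for every hypergraph. Indeed, projection and submultiplicativity give
\[
\tmix^{\RW(1)}(\eps)\le\tmix^{\IP(k)}(\eps)\le C\,\tmix^{\RW(1)}(\eps).
\]
This contains Theorems 1.1 and 1.2 of \cite{HP} and the uniform case of its Theorem 1.4, with no assumption on $k$, $\delta$, the degrees or the heat kernel. The case $k=2$ answers a question left open there.
\item By projection, the upper bounds also hold for $\EX(k)$.
\end{enumerate}
\end{rmk}

It is natural to ask whether the hypothesis on $\delta$ can be removed for all permutation laws. It cannot.

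\begin{prop}[Arbitrary laws]\label{P:example}
For every prime $q\ge5$ there is a reversible interchange process on $n=q^2$ vertices, with $\IP(n)$ irreducible and $Rn^{-2}\le1/q$, such that
\[
\tmix^{\IP(2)}(\eps)\le C\log(1/\eps)\quad(\eps\le1/4),
\qquad
\tmix^{\IP(k)}\ge\frac{k}{16q}\quad(3\le k\le n).
\]
\end{prop}

For $k=\lceil q\log^2q\rceil$ and $\eps=1/k$ this example has $\delta=O(\log^3n)$, and yet $\tmix^{\IP(k)}(\eps)/\tmix^{\IP(2)}(\eps)$ tends to infinity. So for general laws the hypothesis $\delta<1$ is sharp up to logarithmic factors.

We next turn to spectral gaps. The following bound was obtained in \cite[Theorem 1.6]{HP}, with an unspecified constant, for $k=2$ and in the regime of rare interactions.

\begin{thm}[Bound on the relaxation time]\label{T:gap}
Every uniform interchange process satisfies, for all $1\le k\le n$,
\[
\trel^{\RW(1)}\le\trel^{\IP(k)}\le800\,\trel^{\RW(1)}.
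\]
\end{thm}

Caputo's conjecture is that $800$ can be replaced by $1$; we do not prove this. Theorem \ref{T:gap} is deduced from a comparison principle for graphs. Let $\cS_V$ be the symmetric group of $V$ and $\tau_{xy}$ the transposition of $x$ and $y$. For non-negative weights $w=(w_{xy})$ on unordered pairs, and functions $g:V\to\RR$ and $f:\cS_V\to\RR$, set
\[
\cE^{\RW}_w(g)=\sum_{\{x,y\}}w_{xy}\big(g(x)-g(y)\big)^2,\qquad
\cE^{\IP}_w(f)=\sum_{\{x,y\}}w_{xy}\sum_{\sigma\in\cS_V}\big(f(\sigma)-f(\tau_{xy}\sigma)\big)^2 .
\]

\begin{thm}[Comparison of Dirichlet forms]\label{T:comp}
If $\cE^{\RW}_{w'}(g)\le\cE^{\RW}_{w}(g)$ for all $g$, then $\cE^{\IP}_{w'}(f)\le400\,\cE^{\IP}_{w}(f)$ for all $f$.
\end{thm}

The case of constant $w'$ is Conjecture 2 of Hermon and Salez \cite{HS}. The proof is short and does not use the octopus inequality.

\subsection{Oliveira's conjecture and earlier work}

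Oliveira \cite{Ol} proved $\tmix^{\EX(k)}(\eps)\le C\tmix^{\RW(1)}\log(n/\eps)$ for weighted graphs. His conjecture appears in the literature in two forms:
\begin{equation}\label{e:Oconj}
\tmix^{\IP(n)}\le C\,\trel^{\RW(1)}\log n
\qquad\text{and}\qquad
\tmix^{\EX(k)}(\eps)\le C\,\tmix^{\RW(k)}(\eps);
\end{equation}
see \cite[Conjecture 1]{HS} and \cite[\S1.2]{HP}. Theorems \ref{T:full} and \ref{T:main} prove both, the second for $\eps\le1/4$, and extend them to hypergraphs.\footnote{Some restriction on $\eps$ is needed. Take a path on four vertices whose outer edges have rate $1$ and whose middle edge has rate $r\to0$. In bounded time $\RW(2)$ gets close to distance $3/4$ from equilibrium, whereas $\EX(2)$ started on an outer edge remains close to distance $5/6$ for times $o(1/r)$. So the second form fails at $\eps=4/5$.}

The first form was known for regular graphs with $\tmix^{\RW(1)}\asymp\trel^{\RW(1)}$ \cite{AK} and for products of bounded graphs \cite{HS}. The second was known for several classes of graphs and ranges of $k$ \cite{HP20,HP}. The strongest general results that we know of are due to Alon \cite{Al}, who builds on Hermon, Kozma and Salez \cite{HKS}. For all weighted graphs he proves
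\[
\tmix^{\IP(n)}\le C\,\trel^{\RW(1)}\log^2n,\qquad \tmix^{\EX(k)}\le C\,\trel^{\RW(1)}\log n .
\]
He also proves the eigenvalue bound \eqref{e:level} below for Young diagrams whose first row has length at least $n/2$.

Several of our tools are borrowed. We follow one red particle conditionally on some black ones, as in \cite{Mo,Ol,HP}, and Lemma \ref{L:nomeet} is a variant of \cite[Lemma 3.1]{HP}. Exchanging two particles at a collision is used in \cite{Mo,Mo09}. Combining \eqref{e:chain} with a second moment of the conditional law is familiar from \cite{MRS}. The passage from most particles to all of them (Lemma \ref{L:transfer} and its application) is an argument that we recall from work on the Thorp shuffle \cite{OAI}; we prove it in full but claim no novelty for it.

Section \ref{s:main} deduces Theorem \ref{T:main} from Theorem \ref{T:full}, and Section \ref{s:full} deduces Theorem \ref{T:full} from Theorem \ref{T:gap}. Section \ref{s:example} contains the example. Section \ref{s:comp}, which does not depend on Sections \ref{s:main}--\ref{s:example}, proves Theorems \ref{T:gap} and \ref{T:comp}.

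\section{Preliminaries}

\subsection{Notation and basic definitions}

Processes are uniform unless we say otherwise. We write $(V)_k$ for the set of $k$-tuples of distinct vertices, $\cL[X]$ for the law of $X$, and $\pi$ for the uniform law on the state space at hand. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ are taken with respect to counting measure. For $g:V\to\RR$ we put $\bar g=n^{-1}\sum_xg(x)$.

Let $P_e$ be the orthogonal projection of $\RR^V$ which replaces the values on $e$ by their average. The generator of $\RW(1)$ is $-L$, where $L=\sum_er_e(\Id-P_e)$, and its jump rates are
\[
c_{xy}=\sum_{e\ni x,y}\frac{r_e}{|e|}\qquad(x\ne y).
\]
Set $p_t=e^{-tL}$, $\gamma=1/\trel^{\RW(1)}$ and $d(t)=\max_x\|p_t(x,\cdot)-\pi\|\tv$. The Poincar\'e inequality reads
\begin{equation}\label{e:poinc}
\frac\gamma n\sum_{\{x,y\}}(g(x)-g(y))^2=\gamma\|g-\bar g\|_2^2\le\langle g,Lg\rangle=\sum_{\{x,y\}}c_{xy}(g(x)-g(y))^2 .
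\end{equation}
Taking $g$ to be the indicator of $x$ gives
\begin{equation}\label{e:degree}
\gamma/2\le c_x:=\sum_{y\ne x}c_{xy}\le\sum_er_e .
\end{equation}

Consider an irreducible chain on $N$ states with symmetric generator, and let $d_*(t)$ be its worst-case distance from equilibrium. We use the standard bounds \cite[Chapters 4 and 20]{LP}
\begin{equation}\label{e:standard}
d_*(jt)\le(2d_*(t))^j\quad(j\in\mathbb N),\qquad \tfrac12e^{-t/\trel}\le d_*(t)\le Ne^{-t/\trel}.
\end{equation}
If $\mu$ is a law on a set of size $N$, then
\begin{equation}\label{e:trunc}
\mu\{u:\mu(u)>2/N\}\le2\|\mu-\pi\|\tv .
\end{equation}
Finally, let $(X_1,\dots,X_k)$ be a random element of $(V)_k$. Replacing its conditional laws by uniform ones, one coordinate at a time, shows that
\begin{equation}\label{e:chain}
\|\cL[(X_1,\dots,X_k)]-\pi\|\tv\le\sum_{j=1}^k\EE\big\|\cL[X_j\mid X_1,\dots,X_{j-1}]-\mathrm{Unif}(V\setminus\{X_1,\dots,X_{j-1}\})\big\|\tv .
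\end{equation}

\subsection{Graphical construction}

The \emph{schedule} $\omega$ is the Poisson process that specifies which hyperedges ring and when. To each ring attach an independent uniform permutation of its hyperedge. Let $I_{[s,t]}\in\cS_V$ be the composition of the permutations in $[s,t]$, and put $I_t=I_{[0,t]}$. Then $I_t(\bx)=(I_t(x_1),\dots,I_t(x_k))$ is $\IP(k)$ started from $\bx$. We think of every vertex as carrying a particle. Define
\[
Q_{[s,t]}(x,y)=\PP[I_{[s,t]}(x)=y\mid\omega].
\]
If $e_1,\dots,e_j$ are the hyperedges that ring in $[s,t]$, in order, then $Q_{[s,t]}=P_{e_1}\cdots P_{e_j}$. In particular this matrix is doubly stochastic.

Two particles \emph{meet} during a time interval if, at some ring in that interval, both lie in the ringing hyperedge. Let $M_{xy}$ be the event that the particles started from $x$ and $y$ meet during $[0,t]$.

\subsection{Some auxiliary results}

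We state the next three lemmas for $[0,t]$, and will apply them on other intervals by the Markov property. Part (a) of the first is the basic estimate for the averaging process \cite{AL}. Part (b) is a conditional version of Liggett's correlation inequality \cite[Chapter VIII]{Li}.

\begin{lemma}\label{L:avg}
Let $Q=Q_{[0,t]}$.
\begin{enumerate}
\item[(a)] For $g:V\to\RR$ we have $\EE\|Qg-\bar g\|_2^2=\EE\|Q^{\top}g-\bar g\|_2^2\le e^{-\gamma t}\|g\|_2^2$.
\item[(b)] For $\phi:V\to[0,\infty)$ and $S\subseteq V$ we have $\EE\big[\prod_{x\in S}\phi(I_t(x))\mid\omega\big]\le\prod_{x\in S}(Q\phi)(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By time reversal, $Q$ and $Q^\top$ have the same law. The vector $g_t=Q_{[0,t]}^\top g-\bar g$ jumps to $P_eg_t$ at rate $r_e$. Since $P_e$ is an orthogonal projection,
\[
\frac{\mathrm d}{\mathrm dt}\EE\|g_t\|_2^2=-\EE\langle g_t,Lg_t\rangle\le-\gamma\,\EE\|g_t\|_2^2,
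\]
which gives (a). For a single ring of $e$, statement (b) is Maclaurin's inequality: the mean product of $j$ values of $\phi|_e$, sampled without replacement, is at most the $j$th power of their mean. The general case follows by integrating out the permutations from last to first.
\end{proof}

\begin{lemma}\label{L:switch}
For distinct $x,y$ and $\sigma\in\cS_V$ we have $\PP[M_{xy},\,I_t=\sigma\mid\omega]=\PP[M_{xy},\,I_t=\sigma\tau_{xy}\mid\omega]$.
\end{lemma}

\begin{proof}
Let $u,v$ be the positions of the two particles just before their first meeting. Precompose the permutation at that ring with $\tau_{uv}$. Given $\omega$, this is a measure-preserving involution of $M_{xy}$, and it turns $I_t$ into $I_t\tau_{xy}$.
\end{proof}

\begin{lemma}\label{L:nomeet}
Let $(\bz,x)\in(V)_{j+1}$, $M=\bigcup_iM_{xz_i}$ and $\beta\in(0,1)$. There is an event $G\subseteq M^c$, determined by time $t$, such that $\PP[M^c\setminus G]\le\beta$ and, for all $\by$ and $u$,
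\[
\PP[G,\,I_t(\bz)=\by,\,I_t(x)=u]\le\beta^{-1}\,\PP[I_t(\bz)=\by]\,p_t(x,u).
\]
\end{lemma}

\begin{proof}
Call the particles from $\bz$ black and the one from $x$ red. For each ring of a hyperedge containing a black particle, the \emph{black record} lists the time, the hyperedge and the new black positions. Define the red record similarly. Then $M^c$ is the event that no listed hyperedge contains both colours when it rings. Let $\lambda_s$ be the total rate of the hyperedges containing both colours at time $s$, and let $\Lambda=\int_0^t\lambda_s\,\mathrm ds$.

We compare $\PP$ with two other laws on pairs of records. Under $\PP'$ the records are independent, with their original marginals. Under $\PP''$ the dynamics is the original one, except that rings involving both colours are suppressed. On $M^c$, each recorded jump has the same rate under all three laws. The total jump rate at time $s$ is larger by $\lambda_s$ under $\PP'$ than under $\PP$, and smaller by $\lambda_s$ under $\PP''$. Therefore
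\[
\mathrm d\PP=e^{\Lambda}\,\mathrm d\PP'=e^{-\Lambda}\,\mathrm d\PP''\qquad\text{on }M^c.
\]
Take $G=M^c\cap\{e^\Lambda\le1/\beta\}$. Comparison with $\PP''$ gives $\PP[M^c\setminus G]\le\beta$, and comparison with $\PP'$ gives the other claim.
\end{proof}

\begin{lemma}\label{L:RWk}
For $k\ge1$ and $\eps\le1/4$ we have $\tmix^{\RW(1)}(\eps/k)\le6\,\tmix^{\RW(k)}(\eps)$.
\end{lemma}

\begin{proof}
Let $t=\tmix^{\RW(k)}(\eps)$, so that $d(t)\le1/4$. The affinity $\sum_u\sqrt{\mu(u)\nu(u)}$ is multiplicative under products, and lies between $1-\|\mu-\nu\|\tv$ and $(1-\|\mu-\nu\|\tv^2)^{1/2}$. Starting all $k$ walks at a worst vertex, we obtain $1-\eps\le e^{-kd(t)^2/2}$. Hence $d(t)^2\le3\eps/k$, and $d(6t)\le(2d(t))^6\le(12\eps/k)/16$.
\end{proof}

\section{Proof of bound for hypergraphs: Theorem \ref{T:main}}\label{s:main}

Theorem \ref{T:full} will deal with the case in which $k/\eps$ exceeds a small power of $n$, so the work here concerns the opposite case. We allow the particles to meet as often as they like. The point is that a particle which meets few others probably avoids the black ones, while a particle which meets many others is spread out by those very meetings.

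Throughout this section we fix $\beta\in(0,1/4]$ and $T>0$ with
\begin{equation}\label{e:regime}
k\le\beta^{-1},\qquad n\ge\beta^{-26},\qquad d(T)\le\beta^7 .
\end{equation}
By \eqref{e:standard} we have $e^{-\gamma T}\le2\beta^7$. We first show that a pair of particles spreads out.

\begin{lemma}\label{L:pair}
Let $(X_t,Y_t)$ be $\IP(2)$, started from any configuration. There is an event $G$, determined by time $3T$, such that $\PP[G^c]\le10\beta$ and
\[
\PP[G,\,X_{3T}=u,\,Y_{3T}=v]\le5\beta^{-4}n^{-2}\qquad\text{for all }u,v.
\]
\end{lemma}

\begin{proof}
Write $Q'=Q_{[T,2T]}$, $Q=Q_{[2T,3T]}$ and $(x,y)=(X_{2T},Y_{2T})$. For $z,w\in V$ put
\[
\phi_z(w)=\sqrt{Q(w,z)}\;\mathbf 1\{Q(w,z)>1/(\beta n)\}.
\]
As $Q$ is doubly stochastic, $\sum_z\phi_z(w)^2\le1$ and $\bar\phi_z\le n^{-1}\sum_wQ(w,z)\sqrt{\beta n}=\sqrt{\beta/n}$. Let $F(w)=\sum_z(Q'\phi_z)(w)^2$. This function takes values in $[0,1]$ by Jensen's inequality, and it is independent of $(X_T,Y_T)$. We condition on $Q$ and apply both parts of Lemma \ref{L:avg} on $[T,2T]$:
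\begin{align}
\EE\sum_z\phi_z(x)\phi_z(y)&\le\EE\sum_z(Q'\phi_z)(X_T)\,(Q'\phi_z)(Y_T)\le\tfrac12\EE[F(X_T)+F(Y_T)]\notag\\
&\le d(T)+\frac1n\EE\sum_z\|Q'\phi_z\|_2^2\notag\\
&\le d(T)+\EE\sum_z\bar\phi_z^{\,2}+\frac{e^{-\gamma T}}n\EE\sum_z\|\phi_z\|_2^2
\le d(T)+\beta+e^{-\gamma T}\le2\beta.\label{e:overlap}
\end{align}

Let $M$ be the event that the two particles meet during $[2T,3T]$. Call $z$ \emph{heavy} if $\max\{Q(x,z),Q(y,z)\}>1/(\beta^2n)$. There are at most $2\beta^2n$ heavy vertices. By Lemma \ref{L:switch},
\begin{align*}
\PP[M,\,X_{3T}=z\mid\omega,x,y]&=\PP[M,\,Y_{3T}=z\mid\omega,x,y]\\
&\le\min\{Q(x,z),Q(y,z)\}\le\frac1{\beta n}+\phi_z(x)\phi_z(y).
\end{align*}
Let $G_1$ be the event that $M$ occurs and neither $X_{3T}$ nor $Y_{3T}$ is heavy. Summing over heavy $z$ and using \eqref{e:overlap} gives $\PP[M\setminus G_1]\le2(2\beta+2\beta)=8\beta$. If $u\ne v$ are not heavy, then Lemma \ref{L:avg}(b) with $\phi=\mathbf 1_{\{u,v\}}$ gives
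\[
\PP[X_{3T}=u,\,Y_{3T}=v\mid\omega,x,y]\le\big(Q(x,u)+Q(x,v)\big)\big(Q(y,u)+Q(y,v)\big)\le4\beta^{-4}n^{-2}.
\]
Hence $\PP[G_1,\,X_{3T}=u,\,Y_{3T}=v]\le4\beta^{-4}n^{-2}$ for all $u,v$.

To treat $M^c$, condition on $(x,y)$ and take the event supplied by Lemma \ref{L:nomeet} on $[2T,3T]$. Let $G_2$ be its intersection with $\{p_T(x,X_{3T})\le2/n\}$ and $\{p_T(y,Y_{3T})\le2/n\}$. By \eqref{e:trunc}, $\PP[M^c\setminus G_2]\le\beta+4d(T)\le2\beta$. Moreover
\[
\PP[G_2,\,X_{3T}=u,\,Y_{3T}=v]\le4\beta^{-1}n^{-2}\le\beta^{-4}n^{-2}.
\]
The event $G=G_1\cup G_2$ has the required properties.
\end{proof}

Next we show that one particle spreads out even when we are told where the others are.

\begin{lemma}\label{L:warm}
Let $0\le j<k$ and $(\bz,x)\in(V)_{j+1}$. There is an event $G$, determined by time $4T$, such that $\PP[G^c]\le15k\beta$ and, for all $\by$ and $u$,
\[
\PP[G,\,I_{4T}(\bz)=\by,\,I_{4T}(x)=u]\le\frac{3\beta^{-5}}n\,\PP[I_{4T}(\bz)=\by].
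\]
\end{lemma}

\begin{proof}
Colour the particles from $\bz$ black, the one from $x$ red, and all others white. In this proof only meetings during $[3T,4T]$ count, and particles are named by their positions at time $3T$. Let $N(w)$ be the number of distinct particles that $w$ meets, and put
\[
\psi(w,w')=\PP[w\text{ meets }w',\ N(w)<\beta^5n].
\]
Then $\sum_{w\ne w'}\psi(w,w')\le\beta^5n^2$. Let $G_1$ be the event that the red particle meets at least $\beta^5n$ particles. By Lemma \ref{L:pair} and the Markov property, the probability that the red particle meets a given black one and $G_1$ fails is at most $10\beta+5\beta^{-4}\beta^5=15\beta$.

Now condition on $I_{3T}$, and let $B$ be the event $\{I_{4T}(\bz)=\by\}$. On $G_1$ the red particle meets at least $\beta^5n-k\ge\beta^5n/2$ white particles. Exchanging the final positions of the red particle and a white one does not affect $B$. So Lemma \ref{L:switch} gives, for the conditional probabilities,
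\begin{align*}
\frac{\beta^5n}2\,\PP[G_1,\,B,\,\text{red ends at }u]
&\le\sum_{w\text{ white}}\PP[\text{red meets }w,\,B,\,\text{red ends at }u]\\
&=\sum_{w\text{ white}}\PP[\text{red meets }w,\,B,\,w\text{ ends at }u]\le\PP[B].
\end{align*}
Still conditioning on $I_{3T}$, let $G_2$ be the event from Lemma \ref{L:nomeet} on $[3T,4T]$, intersected with $\{p_T(I_{3T}(x),I_{4T}(x))\le2/n\}$. Then
\[
\PP[G_2,\,B,\,\text{red ends at }u]\le\frac{2}{\beta n}\PP[B]\le\frac{\beta^{-5}}n\PP[B].
\]
The probability that the red particle meets no black one and $G_2$ fails is at most $\beta+2d(T)\le2\beta$. Take $G=G_1\cup G_2$ and average over $I_{3T}$. We have $\PP[G^c]\le15j\beta+2\beta\le15k\beta$.
\end{proof}

Once the red particle is spread out, the black positions carry too little information to prevent it from mixing.

\begin{lemma}\label{L:decay}
Let $j\le k$ and $\bz\in(V)_j$. Suppose that $h:V\to[0,K/n]$ satisfies $\sum_xh(x)\le1$. Then
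\[
\sum_{\by\in(V)_j}\sum_{u\in V}\Big|\EE\big[\big(h(I_T^{-1}(u))-\bar h\big)\mathbf 1\{I_T(\bz)=\by\}\big]\Big|
\le K\sqrt{\frac{2k\log n}n}+\sqrt{Ke^{-\gamma T}}.
\]
\end{lemma}

\begin{proof}
Let $s_\by(u)\in\{-1,1\}$ be the sign of the $(\by,u)$ term. With $\mathbf Y=I_T(\bz)$ and $Q=Q_{[0,T]}$, the left-hand side equals
\begin{equation}\label{e:split}
\EE\sum_xh(x)\big(s_{\mathbf Y}(I_T(x))-(Qs_{\mathbf Y})(x)\big)+\EE\sum_us_{\mathbf Y}(u)\big((Q^\top h)(u)-\bar h\big).
\end{equation}
By Cauchy--Schwarz and Lemma \ref{L:avg}(a), the second term is at most $(ne^{-\gamma T}\|h\|_2^2)^{1/2}\le(Ke^{-\gamma T})^{1/2}$.

For $S\subseteq V$ put $\xi^S_\by=\sum_{x\in S}\big(s_\by(I_T(x))-(Qs_\by)(x)\big)$. Lemma \ref{L:avg}(b) with $\phi=e^{\theta s_\by}$, followed by Hoeffding's lemma, gives $\EE e^{\theta\xi^S_\by}\le e^{\theta^2n/2}$ for all $\theta>0$. There are at most $n^k$ choices of $\by$, so
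\[
\EE\,\xi^S_{\mathbf Y}\le\EE\max_\by\xi^S_\by\le\inf_{\theta>0}\Big(\frac{k\log n}\theta+\frac{\theta n}2\Big)=\sqrt{2nk\log n}.
\]
The first term of \eqref{e:split} equals $\int_0^{K/n}\EE\,\xi^{\{h>a\}}_{\mathbf Y}\,\mathrm da$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
The second inequality is Lemma \ref{L:RWk}. For the first, write $t_0=\tmix^{\RW(1)}(\eps/k)$. By \eqref{e:standard}, $t_0\ge\frac12\gamma^{-1}\log(k/\eps)$. If $n<(k/\eps)^{104}$, then projection and Theorem \ref{T:full} give
\[
\tmix^{\IP(k)}(\eps)\le C\gamma^{-1}\log(n/\eps)\le210\,Ct_0 .
\]

Otherwise set $\beta=(\eps/k)^4$ and $T=56t_0$. Then $d(T)\le(2\eps/k)^{56}\le\beta^7$, so \eqref{e:regime} holds. Fix $j<k$ and $(\bz,x)\in(V)_{j+1}$, and take $G$ from Lemma \ref{L:warm}. We can write
\[
\PP[G,\,I_{4T}(\bz)=\by,\,I_{4T}(x)=u]=\PP[I_{4T}(\bz)=\by]\,h_\by(u),
\]
where each $h_\by$ satisfies the hypotheses of Lemma \ref{L:decay} with $K=3\beta^{-5}$. Since $\log n\le\sqrt n$, the bound in that lemma is at most $3\sqrt2\,\beta+\sqrt6\,\beta\le7\beta$.

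Apply the lemma on $[4T,5T]$ for each $\by$. It shows that the law of $I_{5T}(\bz,x)$, restricted to $G$, is within $\ell^1$ distance $7\beta$ of the measure
\[
(\by',u)\longmapsto\sum_\by\PP[I_{4T}(\bz)=\by]\;\bar h_\by\;\PP[I_T(\by)=\by'].
\]
This measure has mass $\PP[G]$ and is dominated by $\cL[I_{5T}(\bz)]\otimes\mathrm{Unif}(V)$. Therefore
\[
\big\|\cL[I_{5T}(\bz,x)]-\cL[I_{5T}(\bz)]\otimes\mathrm{Unif}(V)\big\|\tv\le\PP[G^c]+\tfrac72\beta .
\]
Replacing $\mathrm{Unif}(V)$ by the uniform law on the vertices outside $I_{5T}(\bz)$ costs at most $k/n\le\beta$. So at time $5T$ each term of \eqref{e:chain} is at most $20k\beta$, and their sum is at most $20k^2\beta\le\eps$. We conclude that $\tmix^{\IP(k)}(\eps)\le280t_0$.
\end{proof}

\section{Proof of bound for $n$ particles: Theorem \ref{T:full}}\label{s:full}

We first mix four fifths of the particles, chosen at random, and then recover the rest by Fourier analysis.

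For $2\le m\le n$, let $\Omega$ be the set of triples $(W,x,y)$ with $W\subseteq V$, $|W|=m$ and $x,y\in W$; we allow $x=y$. Define a chain on $\Omega$ as follows. When $e$ rings, replace $W\cap e$ by a uniform subset of $e$ of the same size. Then move each of $x,y$ that lies in $e$, independently, to a uniform point of this new subset.

\begin{lemma}\label{L:triple}
This chain has a symmetric generator, and its spectral gap is at least $c\gamma(m-1)/(n-1)$.
\end{lemma}

\begin{proof}
For each $e$, group the states into classes according to the set $W\setminus e$, which of $x,y$ lie in $e$, and the positions of those that do not. A ring of $e$ resamples the state uniformly within its class. So the generator is symmetric, and its Dirichlet form with respect to counting measure is
\[
\cD(F)=\sum_er_e\sum_{\cC}\sum_{s\in\cC}(F(s)-F_\cC)^2,
\]
where $\cC$ ranges over the classes for $e$ and $F_\cC$ is the mean of $F$ on $\cC$.

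Let $\Omega_0=\{x=y\}$ and $\Omega_1=\{x\ne y\}$, and let $a_i$ be the mean of $F$ on $\Omega_i$. The group $\cS_V$ acts transitively on each $\Omega_i$, and each non-empty set $\cC\cap\Omega_i$ is an orbit of $\cS_e$. Replacing $F_\cC$ by the separate means on $\cC\cap\Omega_0$ and $\cC\cap\Omega_1$ can only decrease $\cD(F)$. The result is the sum of the Dirichlet forms of the projections of $\IP(n)$ to $\Omega_0$ and to $\Omega_1$. Theorem \ref{T:gap} therefore gives
\begin{equation}\label{e:S}
S:=\sum_{\Omega_0}(F-a_0)^2+\sum_{\Omega_1}(F-a_1)^2\le\frac{800}\gamma\,\cD(F).
\end{equation}

It remains to compare $a_0$ with $a_1$. If $x,y\in e$, then $(W,x,x)$ and $(W,x,y)$ lie in the same class $\cC$, and the squared difference of $F$ at these states is at most $2(F(W,x,x)-F_\cC)^2+2(F(W,x,y)-F_\cC)^2$. For a given $e$, each state occurs in at most $|e|$ such pairs. Multiplying by $r_e/|e|$ and summing, we get
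\begin{equation}\label{e:flow}
\sum_{(W,x,y)\in\Omega_1}c_{xy}\big(F(W,x,x)-F(W,x,y)\big)^2\le2\cD(F).
\end{equation}
Put $b_{xy}=c_{xy}/c_x$. Then $\sum_{y\ne x}b_{xy}=1$, and $b_{xy}\le2c_{xy}/\gamma$ by \eqref{e:degree}. Also
\[
\sum_{(W,x,y)\in\Omega_1}b_{xy}=n\binom{n-2}{m-2}=\frac{m-1}{n-1}|\Omega_0|.
\]
Multiply the inequality
\[
\tfrac13(a_0-a_1)^2\le(a_0-F(W,x,x))^2+(F(W,x,x)-F(W,x,y))^2+(F(W,x,y)-a_1)^2
\]
by $b_{xy}$ and sum over $\Omega_1$. By \eqref{e:flow},
\[
\frac{m-1}{n-1}|\Omega_0|(a_0-a_1)^2\le3\Big(S+\frac4\gamma\cD(F)\Big).
\]
Since $\sum_\Omega(F-a_1)^2\le2S+2|\Omega_0|(a_0-a_1)^2$, the lemma follows from \eqref{e:S}.
\end{proof}

\begin{lemma}\label{L:most}
If $n\ge10$ and $k\le4n/5$, then
\[
\frac1{|(V)_k|}\sum_{\bx\in(V)_k}\|\cL[I_t(\bx)]-\pi\|\tv\le n^{3/2}e^{-c\gamma t}.
\]
\end{lemma}

\begin{proof}
Choose $\bx$ uniformly and fix $j\le k$. Colour the first $j-1$ particles black and the $j$th red. Let $W_t$ be the set of vertices with no black particle; it has size $m=n-j+1\ge n/5$. Condition on $\bx$, on $\omega$ and on the black trajectories. The permutations remain independent, and each is uniform subject to its prescribed action on the black particles. Hence, when a hyperedge $e$ containing the red particle rings at time $s$, that particle moves to a uniform point of $W_s\cap e$.

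Let $h_t$ be the conditional law of the red particle, and let $X_t,Y_t$ be two conditionally independent copies of its trajectory. Without the conditioning, $(W_t,X_t,Y_t)$ is the chain of Lemma \ref{L:triple}, started uniformly on $\Omega_0$. Let $H_t$ be its semigroup and $\lambda\ge c\gamma$ its spectral gap. As $\pi(\Omega_0)=1/m$,
\[
\EE\sum_{u\in W_t}\Big(h_t(u)-\frac1m\Big)^2=\PP[X_t=Y_t]-\frac1m
=\frac{\mathrm{Cov}_\pi(\mathbf 1_{\Omega_0},H_t\mathbf 1_{\Omega_0})}{\pi(\Omega_0)}\le e^{-\lambda t}.
\]
So $\EE\|h_t-\mathrm{Unif}(W_t)\|\tv\le\sqrt n\,e^{-\lambda t/2}$. By convexity, this also bounds the $j$th term of \eqref{e:chain}, averaged over $\bx$. Now sum over $j$.
\end{proof}

We will use the following theorem of Liebeck and Shalev \cite[Theorem 1.1]{LS}. For fixed $s>0$, summing over the irreducible representations of the symmetric group on $m$ points,
\begin{equation}\label{e:LS}
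\sum_\rho(\dim\rho)^{-s}=2+O(m^{-s})\qquad(m\to\infty).
\end{equation}
For a measure $\nu$ on $\cS_V$ we write $\hat\nu(\rho)=\sum_\sigma\nu(\sigma)\rho(\sigma)$.

\begin{lemma}\label{L:transfer}
Partition $V$ into $V_1,\dots,V_4$ and let $H_i=\cS_{V_i}$. Let $\nu$ be a non-negative measure on $\cS_V$ of mass at most one, such that $\nu(\sigma H_i)\le2\pi(\sigma H_i)$ for all $\sigma$ and $i$. Then $\|\hat\nu(\rho)\|_{\mathrm{op}}\le CD^{-1/8}$ for every irreducible unitary representation $\rho$ of dimension $D$.
\end{lemma}

\begin{proof}
Decompose the representation space orthogonally into irreducible representations of $H_1\times\dots\times H_4$. Each is a tensor product of four factors, one of which has dimension at most $D^{1/4}$. So the space is an orthogonal sum $U_1\oplus\dots\oplus U_4$, where $U_i$ is $H_i$-invariant and all its irreducible $H_i$-constituents have dimension at most $D^{1/4}$.

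Take a unit vector $v\in U_i$, and let $U$ be the span of $\rho(H_i)v$. Since $U$ is a quotient of the regular representation of $H_i$, it contains each irreducible representation $\kappa$ at most $\dim\kappa$ times. By \eqref{e:LS},
\[
\dim U\le\sum_{\kappa:\,\dim\kappa\le D^{1/4}}(\dim\kappa)^2\le D^{3/4}\sum_\kappa(\dim\kappa)^{-1}\le CD^{3/4}.
\]
Let $\Pi_\sigma$ be the orthogonal projection onto $\rho(\sigma)U$. It depends only on the coset $\sigma H_i$, and by Schur's lemma its average under $\pi$ is $(\dim U/D)\,\Id$. For any unit vector $w$ we thus have
\[
|\langle w,\hat\nu(\rho)v\rangle|^2\le\sum_\sigma\nu(\sigma)\|\Pi_\sigma w\|^2\le2\sum_\sigma\pi(\sigma)\|\Pi_\sigma w\|^2=\frac{2\dim U}D\le CD^{-1/4}.
\]
Splitting a general vector into its four components finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:full}]
For bounded $n$ the claim follows from Theorem \ref{T:gap} and \eqref{e:standard}, so we may assume that $n$ is large. Let $t=C_1\gamma^{-1}\log n$, with the constant $C_1$ chosen so that both $e^{-\gamma t/2}$ and the bound in Lemma \ref{L:most} are at most $n^{-2}$. Put $\mu=\cL[I_t]$.

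Partition $V$ at random into four sets of sizes $\lfloor n/4\rfloor$ or $\lceil n/4\rceil$. Specifying the coset $I_tH_i$ is the same as specifying $I_t$ on $V\setminus V_i$. By Lemma \ref{L:most}, there is a partition for which the distances from uniform of the four laws $\cL[I_tH_i]$ add up to at most $4n^{-2}$. Obtain $\nu$ from $\mu$ by deleting every coset $\sigma H_i$ with $\mu(\sigma H_i)>2\pi(\sigma H_i)$. By \eqref{e:trunc}, the mass $|\nu|$ of $\nu$ is at least $1-8n^{-2}$, and Lemma \ref{L:transfer} applies to $\nu$.

The lemma says nothing useful about the sign representation. However, a single ring makes the sign uniform, so $\hat\mu(\mathrm{sgn})=e^{-t\sum_er_e}\le n^{-2}$ by \eqref{e:degree}. Hence $|\hat\nu(\mathrm{sgn})|\le9n^{-2}$. Cauchy--Schwarz, Plancherel's formula and \eqref{e:LS} now give
\[
\big\|\nu^{*24}-|\nu|^{24}\pi\big\|_1^2\le\sum_{\rho\ne\mathrm{triv}}(\dim\rho)^2\|\hat\nu(\rho)\|_{\mathrm{op}}^{48}
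\le(9n^{-2})^{48}+C\sum_{\dim\rho>1}(\dim\rho)^{-4}\le Cn^{-4}.
\]
It follows that $\|\mu^{*24}-\pi\|\tv\le Cn^{-2}\le1/(2n)$. As $\IP(n)$ is a random walk on a group, this bound holds from every initial state. By \eqref{e:standard}, the distance at time $24jt$ is at most $n^{-j}$. Take $j=\lceil\log(1/\eps)/\log n\rceil$.
\end{proof}

\section{Arbitrary laws: Proof of Proposition \ref{P:example}}\label{s:example}

Let $V=\mathbb F_q^2$, and let the hyperedges be the $q(q+1)$ affine lines, each with rate $1/(q+1)$. When a line rings, apply a uniformly chosen one of its $q(q-1)$ affine bijections. The process is reversible, the total ring rate is $q$, and $R=q^2(q-1)\le n^2/q$.

The affine group of a line is $2$-transitive. So $\IP(2)$ coincides with the two-particle \emph{uniform} process on the same hypergraph. Moreover, $\RW(1)$ jumps between any two vertices at rate $1/(q(q+1))$, whence $d(t)\le e^{-t/2}$. Theorem \ref{T:main} gives $\tmix^{\IP(2)}(\eps)\le C\log(1/\eps)$.

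The moves generate a $2$-transitive group which contains a $q$-cycle and a $(q-1)$-cycle. By Jordan's theorem, a primitive group containing a cycle of prime length at most $n-3$ contains the alternating group. The $(q-1)$-cycle is odd, so $\IP(n)$ is irreducible.

There are at most $q^4=n^2$ possible moves, including the identity. With probability at least $1/2$ there are at most $k/8$ rings by time $k/(16q)$. On that event $\IP(k)$ lies in a fixed set of at most $n^{k/4}$ configurations. On the other hand, $|(V)_k|\ge(n/e)^k\ge n^{k/2}$. The distance from equilibrium is therefore at least $1/2-n^{-k/4}>1/4$. \qed

\section{Comparison of Dirichlet forms: Proof of Theorems \ref{T:gap} and \ref{T:comp}}\label{s:comp}

Fix $f:\cS_V\to\RR$. Write $(\tau_{xy}f)(\sigma)=f(\tau_{xy}\sigma)$ and
\[
\varrho(x,y)=\|f-\tau_{xy}f\|_2,\qquad\varrho(x,x)=0 .
\]
Then $\cE_w^{\IP}(f)=\sum_{\{x,y\}}w_{xy}\varrho(x,y)^2$. Our aim is to show that $\varrho$ is, up to constants, a Euclidean distance.

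\subsection{A Euclidean embedding}

\begin{prop}\label{P:embed}
There is a map $\Phi$ from $V$ to a Euclidean space such that, for all $x,y$,
\[
\tfrac9{49}\,\varrho(x,y)^2\le\|\Phi(x)-\Phi(y)\|^2\le68\,\varrho(x,y)^2 .
\]
\end{prop}

We need the Araki--Yamagami inequality \cite{AY} for the Hilbert--Schmidt norm: for real matrices $F,F'$ of the same shape,
\begin{equation}\label{e:AY}
\big\|(FF^\top)^{1/2}-(F'F'^\top)^{1/2}\big\|\hs\le\sqrt2\,\|F-F'\|\hs .
\end{equation}
Here is the short proof. If $S,S'$ are symmetric, with orthonormal eigenvectors $u_i,u_j'$ and eigenvalues $s_i,s_j'$, then
\[
\big\||S|-|S'|\big\|\hs^2=\sum_{i,j}(|s_i|-|s'_j|)^2\langle u_i,u_j'\rangle^2\le\sum_{i,j}(s_i-s'_j)^2\langle u_i,u_j'\rangle^2=\|S-S'\|\hs^2 .
\]
Apply this to $S=\left(\begin{smallmatrix}0&F\\F^\top&0\end{smallmatrix}\right)$ and the corresponding $S'$, and keep only the upper left block.

\begin{proof}[Proof of Proposition \ref{P:embed}]
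For distinct $x,x',y$ we have $\tau_{x'y}=\tau_{xx'}\tau_{xy}\tau_{xx'}$. As transpositions act isometrically,
\begin{equation}\label{e:quasi}
|\varrho(x,y)-\varrho(x',y)|\le2\varrho(x,x').
\end{equation}
This also holds, trivially, when two of the vertices coincide.

\emph{Step 1: splitting the vertices.} List the pairs of distinct vertices in non-decreasing order of $\varrho$. Let $\{x,x^*\}$ be the first pair containing $x$, and put
\[
s_x=\varrho(x,x^*)=\min_{y\ne x}\varrho(x,y).
\]
The pairs $\{x,x^*\}$ form a forest, because the last pair of a cycle cannot be the first pair of either of its endpoints. So there is a partition $V=A\sqcup B$ that separates every $x$ from $x^*$. Write $\{x,x^*\}=\{a(x),b(x)\}$ with $a(x)\in A$ and $b(x)\in B$.

\emph{Step 2: embedding $A$.} Describe a configuration $\sigma$ by $\eta=\sigma^{-1}$, which gives the label at each vertex, and extend $f$ by zero to all $\eta\in V^V$. The operator $\tau_{xy}$ now exchanges coordinates $x$ and $y$. For $x\in A$, arrange the values $f(\eta)$ in a matrix $F_x(f)$, with row index $(\eta(x),\eta|_B)$ and column index $\eta|_{A\setminus\{x\}}$. Put
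\[
Z_x=\big(F_x(f)F_x(f)^\top\big)^{1/2}.
\]
The rows and columns of $Z_x$ are indexed by $V\times V^B$, a set that does not depend on $x$.

For $x,y\in A$, the matrices $F_x(\tau_{xy}f)$ and $F_y(f)$ agree up to a relabelling of columns. So \eqref{e:AY} gives
\begin{equation}\label{e:upper}
\|Z_x-Z_y\|\hs\le\sqrt2\,\varrho(x,y)\qquad(x,y\in A).
\end{equation}
For $z\in B$, let $U_z$ be the permutation matrix on $V\times V^B$ that exchanges the first coordinate with coordinate $z$. Then $F_x(\tau_{xz}f)=U_zF_x(f)$ for every $x\in A$, and hence
\[
\varrho(x,z)=\|(\Id-U_z)F_x(f)\|\hs=\|(\Id-U_z)Z_x\|\hs .
\]
The matrix $\Id-U_z$ does not depend on $x$ and has operator norm at most $2$. Therefore
\begin{equation}\label{e:lower}
\varrho(x,z)\le\varrho(y,z)+2\|Z_x-Z_y\|\hs\qquad(x,y\in A,\ z\in B).
\end{equation}

\emph{Step 3: embedding $V$.} Define $\Phi(x)=(Z_{a(x)},\,3s_x\mathbf 1_{\{x\}})$. Fix $x\ne y$ and write $\Delta=\|Z_{a(x)}-Z_{a(y)}\|\hs$, so that
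\[
\|\Phi(x)-\Phi(y)\|^2=\Delta^2+9s_x^2+9s_y^2 .
\]
We have $s_x,s_y\le\varrho(x,y)$, so \eqref{e:quasi} gives $\varrho(a(x),a(y))\le5\varrho(x,y)$. By \eqref{e:upper}, $\Delta^2\le50\varrho(x,y)^2$, and the upper bound follows.

For the lower bound, use \eqref{e:quasi} and then \eqref{e:lower} with $z=b(y)$:
\[
\varrho(x,y)\le\varrho(a(x),b(y))+2s_x+2s_y\le\varrho(a(y),b(y))+2\Delta+2s_x+2s_y=2\Delta+2s_x+3s_y .
\]
By Cauchy--Schwarz, $\varrho(x,y)^2\le(4+\frac49+1)\|\Phi(x)-\Phi(y)\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:comp}]
Apply the hypothesis to each coordinate of $\Phi$ and sum. This gives
\[
\cE^{\IP}_{w'}(f)\le\frac{49}9\sum_{\{x,y\}}w'_{xy}\|\Phi(x)-\Phi(y)\|^2\le\frac{49}9\sum_{\{x,y\}}w_{xy}\|\Phi(x)-\Phi(y)\|^2\le\frac{49\cdot68}9\,\cE_w^{\IP}(f),
\]
and $49\cdot68/9<400$.
\end{proof}

\subsection{From graphs to hypergraphs}

\begin{proof}[Proof of Theorem \ref{T:gap}]
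Since $\RW(1)$ is a projection of $\IP(k)$, which is a projection of $\IP(n)$, it is enough to prove the upper bound for $k=n$. The generator of $\IP(n)$ is $-\sum_er_e(\Id-\Pi_e)$, where $\Pi_e$ is the average of the elements of $\cS_e$. We bound it on each non-trivial irreducible representation of $\cS_V$. Let $\lambda$ be the Young diagram of such a representation, and put $\ell=n-\lambda_1\ge1$.

For $S\subseteq V$ of size $m$, let $\Delta_S=\sum_{\{x,y\}\subseteq S}(\Id-\tau_{xy})$. On the irreducible representation of $\cS_S$ with diagram $\kappa$, this operator is the scalar
\[
\theta_\kappa=\binom m2-\sum_{(a,b)\in\kappa}(b-a),
\]
where $(a,b)$ is the box in row $a$ and column $b$; see \cite{DS}. With $j=m-\kappa_1$, we claim that
\begin{equation}\label{e:content}
mj/2\le\theta_\kappa\le mj .
\end{equation}
Indeed, the sum over boxes is at most $\sum_a\binom{\kappa_a}2\le m(\kappa_1-1)/2$. It is also at least $\binom{m-j}2-\binom{j+1}2$, because the $i$th box below the first row, reading row by row, has $b-a\ge-i$.

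By \eqref{e:poinc}, Theorem \ref{T:comp} applies with $w_{xy}=c_{xy}$ and $w'_{xy}=\gamma/n$. Its conclusion is an operator inequality in the regular representation, and so holds in every irreducible one. Together with \eqref{e:content} it shows that, on $\lambda$,
\begin{equation}\label{e:level}
\sum_{\{x,y\}}c_{xy}(\Id-\tau_{xy})\ge\frac\gamma{400n}\Delta_V\ge\frac{\gamma\ell}{800}\,\Id .
\end{equation}

By the branching rule, the restriction of $\lambda$ to $\cS_e$ contains only diagrams $\kappa\subseteq\lambda$, and these have $j\le\ell$. Also, $\Delta_e$ vanishes on the range of $\Pi_e$. Hence \eqref{e:content} gives $\Delta_e\le|e|\,\ell\,(\Id-\Pi_e)$ on $\lambda$. The factor $\ell$ lost here is exactly the one gained in \eqref{e:level}:
\[
\sum_er_e(\Id-\Pi_e)\ge\frac1\ell\sum_e\frac{r_e}{|e|}\Delta_e=\frac1\ell\sum_{\{x,y\}}c_{xy}(\Id-\tau_{xy})\ge\frac\gamma{800}\,\Id .\qedhere
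\]
\end{proof}

\begin{rmk}
If all hyperedges have size at most $m$, then also $\Delta_e\le|e|\,m\,(\Id-\Pi_e)$. The eigenvalues of $\sum_er_e(\Id-\Pi_e)$ on $\lambda$ are then at least $\gamma\ell/(800m)$. The squared dimensions of the diagrams with a given $\ell$ sum to at most $\binom n\ell^2\ell!\le n^{2\ell}$, so Fourier inversion gives
\[
\max_\sigma\big|n!\,\PP[I_t=\sigma]-1\big|\le\sum_{\ell\ge1}\big(n^2e^{-\gamma t/(800m)}\big)^\ell .
\]
In particular, on weighted graphs Theorem \ref{T:full} holds even for the $L^\infty$ mixing time.
\end{rmk}

\end{document}
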